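\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem*{conj}{Conjecture}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\cW}{\mathcal W}
\newcommand{\cH}{\mathcal H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fu}{\mathfrak u}
\newcommand{\hf}{\hat f}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\id}{id}

\begin{document}

\title{Zimmer's conjecture for lattice actions: all real forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the non-volume-preserving case of Zimmer's conjecture for $C^{1+\kappa}$ actions. Let $\Gamma$ be any lattice in a connected semisimple Lie group $G$ with finite center whose simple factors have real rank at least $2$. Then every such action of $\Gamma$ on a compact manifold of dimension less than that of the smallest flag manifold of $G$ preserves a Riemannian metric.
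\end{abstract}

\maketitle

\section{Introduction}

The superrigidity theorem of Margulis \cite{Mar} describes the linear representations of a higher-rank lattice, and Zimmer \cite{Zim} extended it to cocycles. These results suggested that such a lattice has no interesting action on a manifold of small dimension. We use the formulation of \cite{BFH1,ABZ}.

\begin{conj}[Zimmer]
Let $G$ be a connected semisimple Lie group with finite center whose simple factors have real rank at least $2$. Let $\Gamma<G$ be a lattice, $M$ a compact manifold, and $\alpha:\Gamma\to\Diff(M)$ a homomorphism.
\begin{enumerate}
\item If $\dim M<v(G)$, then $\alpha$ preserves a Riemannian metric.
\item If $\dim M<\min(v(G),d(G))$, then $\alpha(\Gamma)$ is finite.
\end{enumerate}
\end{conj}

Here $v(G)$ is the least codimension of a proper parabolic subgroup $Q<G$, and $d(G)$ is the least dimension of a non-trivial homogeneous space of the compact real form of the complexification of ${\rm Ad}(G)$. We also write $n(G)$ for the least dimension of a non-trivial real representation of the Lie algebra of $G$; one has $n(G)>v(G)$. The actions on $G/Q$ show that the bound in (1) is optimal.

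Brown, Fisher and Hurtado \cite{BFH1,BFH2,BFH3} proved the conjecture for $\R$-split groups. For other groups their bound counts the restricted roots outside $Q$ without their multiplicities. Zhang \cite{Zh} obtained the conjectured bound for cocompact lattices in ${\rm SL}(n,\mathbb C)$. The closest earlier work is that of An, Brown and Zhang \cite{ABZ}. They proved the conjecture for all complex groups, for ${\rm SL}(n,\mathbb H)$ with $n\ge5$, for ${\rm SO}^*(2n)$ with $n\ge14$, for $EII$, and for ${\rm SO}(m,n)$ and ${\rm SU}(m,n)$ in ranges where $m\geq n$ is bounded by a quadratic polynomial in $n$. Their list does not contain, for example, ${\rm SL}(3,\mathbb H)$, ${\rm SL}(4,\mathbb H)$, ${\rm SO}(m,2)$ with $m\ge5$, ${\rm SU}(m,2)$ with $m\ge3$, or the groups ${\rm Sp}(m,n)$. Recently Lee and Miller \cite{LM} proved the volume-preserving version of the conjecture, in which $n(G)$ replaces $v(G)$, for smooth actions. Their argument starts from an invariant measure on $M$.

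We prove the conjecture above for every $G$ and every $\Gamma$.

\begin{thm}\label{main}
Let $G,\Gamma,M$ be as in the conjecture, let $\kappa>0$, and let $\alpha:\Gamma\to\Diff^{1+\kappa}(M)$ be a homomorphism. Assume that $\dim M<v(G)$, or that $\dim M=v(G)$ and $\alpha$ preserves a smooth volume density. Then $\alpha$ preserves a continuous Riemannian metric. If moreover $\dim M<d(G)$, then $\alpha(\Gamma)$ is finite.
\end{thm}

Theorem \ref{main} follows from a result that holds in every dimension. It concerns the $G$-action on the suspension $M^\alpha\to G/\Gamma$ and a maximal $\R$-split Cartan subgroup $A$.

\begin{thm}\label{roots}
Let $G,\Gamma$ be as above, and let $\alpha$ be a $C^{1+\kappa}$ action on any compact manifold. Let $\mu$ be an $A$-invariant, $A$-ergodic probability measure on $M^\alpha$ that projects to the Haar measure, and let $\fs$ be the Lie algebra of its stabilizer in $G$. Then for every restricted root $\beta$,
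\[
\dim E_F^\beta\ \ge\ \dim\fg^\beta-\dim(\fg^\beta\cap\fs),
\]
where $E^\beta_F$ is the fiberwise Oseledets space of the functional $\beta$.
\end{thm}

Brown, Rodriguez Hertz and Wang \cite{BRHW2} showed that if $\fg^\beta\not\subset\fs$, then some positive multiple of $\beta$ is a fiberwise exponent. Entropy estimates do not give its multiplicity, since one large exponent could carry the entropy of a whole root space. In \cite{Zh,ABZ} this possibility is excluded when the fiberwise coarse Lyapunov space is a line.

Our proof is a nonlinear version of the high entropy method of Einsiedler and Katok \cite{EK1,EK2}. We apply it to entire coarse Lyapunov manifolds, and not only to orbits of root groups. We first upgrade the product formula for entropy of \cite{BRHW1} to exact holonomy invariance of leafwise measures. This is in the spirit of the invariance principle \cite{Led,AV}; related invariance statements appear in \cite{KRH}. Loops of holonomies then give symmetries of a leafwise measure which cover every element of the root group. Finally we correct these symmetries, one exponent at a time, until they do not move the base point in the fiber direction. Only the exponents equal to roots obstruct the correction.

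\subsection{Further extensions}
Together, Theorem \ref{main} and \cite{LM} give both versions of Zimmer's conjecture for smooth actions. The conjecture is sometimes stated for $C^1$ actions. We do not prove that statement, since we use stable manifolds throughout; see \cite{BDZ} for results in class $C^1$.

\subsection*{Notation}
Manifolds have no boundary, and $0<\kappa\le1$. The letter $C$ denotes constants that may change from line to line. For a measurable partition $\xi$, the atom of $x$ is $\xi(x)$ and its conditional measure is $\mu^\xi_x$.

\section{Preliminary}

Write $\fg=\fc\oplus\fa\oplus\bigoplus_{\beta\in\Sigma}\fg^\beta$ for the restricted root decomposition, where $\fc$ is the compact part of the centralizer of $\fa$. Fix positive roots, with corresponding unipotent group $N$ and minimal parabolic subgroup $P\supset AN$. We identify $\fa$ with $A$ by the exponential map.

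\begin{lemma}\label{sl2}
Let $\gamma\in\Sigma$ and $0\ne Y\in\fg^\gamma$. Then $({\rm ad}\,Y)^2\fg^{-\gamma}=\fg^\gamma$, and $[Y,\fg^{\beta-\gamma}]=\fg^\beta$ for every root $\beta\neq\gamma$ with $\langle\beta,\gamma\rangle>0$.
\end{lemma}
\begin{proof}
The vector $Y$ is the raising element of an $\mathfrak{sl}_2$-triple whose neutral element acts on $\fg^\beta$ by $2\langle\beta,\gamma\rangle/\langle\gamma,\gamma\rangle$. In a finite-dimensional $\mathfrak{sl}_2$-module, the raising operator maps onto each space of positive weight, and its square maps weight $-2$ onto weight $2$. Apply this to the $\gamma$-strings in $\fg$.
\end{proof}

\subsection{Suspension space}
Let $M^\alpha=(G\times M)/\Gamma$, where $(g,x)\gamma=(g\gamma,\alpha(\gamma)^{-1}x)$. The group $G$ acts on the left, and $\pi:M^\alpha\to G/\Gamma$ is the projection. We use the metric and local charts on $M^\alpha$ constructed in \cite[Section 2]{BRHW2}.

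Let $\mu$ be as in Theorem \ref{roots}. Along almost every $A$-orbit, the sizes of these charts and the local $C^{1+\kappa}$ norms of the action of a compact subset of $G$ degenerate subexponentially. Thus the theory of \cite{BRHW1} applies, also when $\Gamma$ is not cocompact; see \cite{BRHW2} and \cite[Section 2]{ABZ}. The bundle $E_F=\ker D\pi$ splits into Oseledets spaces $E^\lambda_F$ indexed by functionals $\lambda\in\fa^*$. The functionals along the $G$-orbits are $0$ and the roots. A \emph{coarse exponent} is a ray $\R_{>0}\lambda$ spanned by a non-zero Lyapunov functional.

\subsection{Coarse Lyapunov foliations}\label{setup}
The following choices are used in the proof of Theorem \ref{roots}. Fix a root $\beta$ with $\beta/2\notin\Sigma$, and let $U$ be the group with Lie algebra $\fu=\fg^\beta\oplus\fg^{2\beta}$. The simple factor containing $U$ has rank at least $2$. So there is a root $\gamma$, not proportional to $\beta$, with $\langle\beta,\gamma\rangle>0$. Put $\delta=\beta-\gamma$. By Lemma \ref{sl2},
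\begin{equation}\label{brackets}
[\fg^\gamma,\fg^\delta]=\fg^\beta,\qquad [\fg^\beta,\fg^\beta]=\fg^{2\beta}.
\end{equation}
Choose $a\in\fa$ with $\gamma(a),\delta(a)<0$, such that distinct Lyapunov functionals take distinct values at $a$ and $a$ acts ergodically on $(M^\alpha,\mu)$. The last condition holds for almost every $a$ by \cite{PS}. We write $f$ for the action of $a$. All conull sets below are taken $f$-invariant.

Let $\chi_1,\dots,\chi_r$ be the coarse exponents that are negative at $a$. Fix a generic $s\in\fa$, and define $t_i$ by $\chi_i(s+t_ia)=0$. We number the $\chi_i$ so that $t_1<\dots<t_r$. Let $\chi_p$ be the ray of $\beta$. Since $\beta=\gamma+\delta$, the index $p$ lies strictly between the indices of $\gamma$ and $\delta$. After interchanging their names, we assume that $\gamma$ has the larger index.

For an interval $I\subset\{1,\dots,r\}$, let $E^I$ be the sum of the Oseledets spaces of the functionals in the rays $\chi_i$, $i\in I$. Let $G^I$ be the unipotent group corresponding to the roots in these rays. We write $E^i,G^i$ when $I=\{i\}$, so that $G^p=U$. The group $G^I$ is the product of the $G^i$ in increasing order, and also in decreasing order. Both factorizations are unique and polynomial.

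The bundle $E^I$ is the intersection of the stable bundles of two elements of $\fa$. We use the following standard facts from \cite[Part 1]{BRHW1} and \cite{BRHW2}.

\smallskip
\noindent{\bf (F1) Leaves.} There is an $A$-invariant measurable foliation $\cW^I$ tangent to $E^I$, and $\cW^J$ subfoliates $\cW^I$ for $J\subset I$. If $b\in\fa$ is negative on the rays of $I$, then the iterates of $b$ contract bounded subsets of almost every leaf exponentially. The same holds for the fiberwise foliation $\cW^I_F$, and the action map $G^I\times\cW^I_F(x)\to\cW^I(x)$ is a diffeomorphism.

For $z\in\cW^I(x)$ we define $g(x,z)\in G^I$ by $z\in g(x,z)\cW^I_F(x)$. Then $\pi z=g(x,z)\pi x$ and $g(x,z)=g(y,z)g(x,y)$.

\smallskip
\noindent{\bf (F2) Charts.} Fix $\varepsilon>0$ and a finite set $B\subset\fa$. There are Lyapunov norms on $E^I(x)$, equal to the maximum of Euclidean norms on the Oseledets spaces, and charts from a ball of fixed large radius in $E^I(x)$ to $\cW^I(x)$, centered at $x$, with these properties.
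\begin{itemize}
\item The charts and their inverses have $C^{1+\kappa}$ norm at most $\ell_0(x)$, where $\ell_0\geq 1$ is measurable and $\ell_0(b^{\pm1}x)\le e^\varepsilon\ell_0(x)$ for $b\in B$.
\item On the unit ball, each $b\in B$ is $\varepsilon$-close in $C^{1+\kappa}$ to its derivative at $0$. This derivative multiplies norms in the Oseledets space of $\lambda$ by factors between $e^{\lambda(b)-\varepsilon}$ and $e^{\lambda(b)+\varepsilon}$.
\end{itemize}
For a given $i\in I$, we may straighten the local leaf of $\cW^i(x)$ so that it is $E^i(x)$ in the chart. There are analogous charts for $\cW^I_F$.

A function $\ell$ is \emph{tempered} if $\log\ell(f^nx)=o(|n|)$ almost everywhere. Since $\log\ell_0\circ b-\log\ell_0$ is bounded, $\ell_0$ grows subexponentially along almost every orbit of each $b\in B$. In particular it is tempered when $a\in B$.

\subsection{Conditional measure}
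Let $\cW$ be $\cW^I$ or $\cW^I_F$. For a partition $\xi$, put $\xi_n=f^n\xi$. We call a measurable partition $\xi$ \emph{adapted} to $\cW$ if $\xi_1$ refines $\xi$ and, for almost every $x$, the atom $\xi(x)$ is a bounded neighborhood of $x$ in its leaf. Atoms are regarded as actual subsets of leaves. Such partitions exist \cite{LY,BRHW1}. As $n\to\infty$, the atoms $\xi_n(x)$ shrink to $x$, and the atoms $\xi_{-n}(x)$ eventually contain any bounded subset of the leaf.

The measures $\mu_x^{\xi_{-n}}$ are the normalized restrictions of a Radon measure on the leaf, defined up to a scalar. For $\cW^I$ we denote this leafwise measure by $m^I_x$. The number $h(\cW)=H_\mu(\xi_1\mid\xi)$ is finite and independent of $\xi$. By the ergodic theorem,
\begin{equation}\label{smb}
-\tfrac1n\log\mu^\xi_x(\xi_n(x))\to h(\cW)\quad\text{almost everywhere.}
\end{equation}
Let $h_G^I$ be the corresponding entropy of the Haar measure on $G/\Gamma$ along $G^I$-orbits. The product formula and the coarse Abramov--Rohlin formula \cite[Theorems 13.1 and 13.6]{BRHW1} give
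\begin{equation}\label{entropy}
h(\cW^I)=\sum_{i\in I}h(\cW^i),\qquad h(\cW^I)=h(\cW^I_F)+h^I_G.
\end{equation}

\section{Proof of the main theorem}

\subsection{Review of BFH}
We use the results of \cite{BFH1,BFH3} in the following form.

\begin{prop}[{\cite[Theorem 3.1]{ABZ}}]\label{reduction}
Let $G,\Gamma$ be as in the conjecture, and let $\alpha$ be a $C^{1+\kappa}$ action with $\dim M<n(G)$. Suppose that every $P$-invariant probability measure on $M^\alpha$ is $G$-invariant. Then $\alpha$ preserves a continuous Riemannian metric. If also $\dim M<d(G)$, then $\alpha(\Gamma)$ is finite.
\end{prop}

\subsection{From $P$ to $G$}

\begin{prop}\label{parabolic}
Let $\mu$ be as in Theorem \ref{roots}, and suppose that $\mu$ is $N$-invariant but not $G$-invariant. Then $\fq=\fc+\fs$ is a proper parabolic subalgebra, and $\dim E_F^\beta\ge\dim\fg^\beta$ whenever $\fg^\beta\not\subset\fq$. In particular, $\dim M\ge\dim\fg/\fq\ge v(G)$.
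\end{prop}
\begin{proof}
The algebra $\fs$ contains $\fa$, so it is graded by the roots. It contains all positive root spaces. If $\beta$ is negative and $0\ne Y\in\fs\cap\fg^\beta$, then $\fg^\beta=({\rm ad}\,Y)^2\fg^{-\beta}\subset\fs$. Thus each root space either lies in $\fs$ or meets it trivially. It follows that $\fq$ is a subalgebra containing the Lie algebra of $P$. It is proper, because the root spaces generate $\fg$ and $\fs\neq\fg$. Now apply Theorem \ref{roots}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Consider a $P$-invariant probability measure on $M^\alpha$. It projects to the Haar measure, which is the only $P$-invariant probability measure on $G/\Gamma$. Almost every $A$-ergodic component $\mu$ is $N$-invariant by Mautner's lemma, and projects to the Haar measure by Moore's ergodicity theorem. By Proposition \ref{reduction}, it suffices to show that each such $\mu$ is $G$-invariant.

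If $\dim M<v(G)$, this follows from Proposition \ref{parabolic}. Suppose that $\dim M=v(G)$ and $\mu$ is not $G$-invariant. By the same proposition, the fiberwise functionals are exactly the roots outside $\fq$. They are all negative, so their sum with multiplicities is non-zero. An invariant volume density would make the logarithm of the fiberwise Jacobian an integrable coboundary, and this sum would vanish.
\end{proof}

The next two sections prove Theorem \ref{roots}. We keep the choices of Section \ref{setup}.

\section{Holonomy invariance of leafwise measures}

\subsection{Holonomy maps}
In this subsection and the next, $I$ is an interval with at least two elements, $i$ is one of its endpoints, and $J=I\setminus\{i\}$. Distances are measured along leaves. The regularity statement below is a simple instance of the smoothness of bunched holonomies; compare \cite{Br}.

\begin{lemma}\label{hol}
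There are $\theta>0$, a tempered function $\ell$, and continuous retractions $q_x:\cW^I(x)\to\cW^i(x)$ such that the following holds for $x,z$ in a conull set with $z\in\cW^I(x)$.
\begin{enumerate}
\item[(a)] We have $q_xq_z=q_x$ and $q_{fx}f=fq_x$. The fiber of $q_x$ through $z$ is $\cW^J(z)$. The map $q_x:\cW^i(z)\to\cW^i(x)$ is a homeomorphism with inverse $q_z$.
\item[(b)] The map $q_x$ has $C^{1+\theta}$ norm at most $\ell(x)$ on the ball of radius $1/\ell(x)$ about $x$.
\item[(c)] If $w\in\cW^i(z)$ and $d(x,z),d(z,w)\le(\ell(x)\ell(z))^{-1}$, then $d(q_xw,w)\le\ell(x)d(x,z)^\theta$.
\item[(d)] The map $q_x$ commutes with $G^i$. If $z\in\cW^J(x)$ and $w\in\cW^i(z)$, then $g(x,q_xw)=g(z,w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $i$ is an endpoint, there is a multiple $s_0$ of $s+t_ia$ at which all Lyapunov functionals in the rays of $J$ are at most $-3$. Let $\sigma>0$ be small in terms of $\kappa$. Choose $t>0$ so that $-\sigma\le t\lambda(a)<0$ for all Lyapunov functionals $\lambda$ in the rays of $I$, and put $b_\pm=\pm s_0+ta$. Both $b_+$ and $b_-$ contract $E^i$ slowly. On $E^J$, the first contracts strongly and the second expands strongly.

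Use (F2) with $B=\{a,b_+,b_-\}$, with $\cW^i$ straightened, and with $\varepsilon$ much smaller than all the $|t\lambda(a)|$. Write the coordinates as $(v,v')\in E^i\times E^J$. Along the orbit of $x$, the chart maps of $b_+$ are contractions of the form
\[
(v,v')\mapsto\big(\psi(v)+O(\varepsilon|v'|),\,v''\big),\qquad |v''|\le e^{-1}|v'|.
\]
Extend each $\psi$ to a diffeomorphism of $E^i$ that is $C\varepsilon$-close to linear. Let $B_n$ be the composition of the first $n$ chart maps, and $\Psi_n$ the composition of the corresponding maps $\psi$. Put $q^{(n)}=\Psi_n^{-1}\circ\pr_{E^i}\circ B_n$. Since $\Lip(\Psi_n^{-1})\le e^{2\sigma n}$, on the unit ball we have
\[
|q^{(n+1)}-q^{(n)}|\le Ce^{(2\sigma-1)n}|v'|,\qquad \|q^{(n)}\|_{C^{1+\kappa}}\le Ce^{5\sigma n}.
\]
By interpolation, $q^{(n)}$ converges in $C^{1+\kappa/2}$ when $\sigma$ is small. The limit $q_x$ is uniformly bounded in this norm and satisfies
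\begin{equation}\label{qest}
|q_x(v,v')-v|\le C|v'|,\qquad q_{b_+x}b_+=b_+q_x
\end{equation}
on a ball of uniform radius. The second identity extends $q_x$ to the whole leaf. This gives (b), with $\ell$ a large power of $2\ell_0$.

For $y,y'\in\cW^I(x)$, write $y\approx y'$ if $\limsup\frac1n\log d(b_+^ny,b_+^ny')\le-\frac12$. By \eqref{qest}, $y\approx q_xy$. Distinct points of $\cW^i(x)$ approach each other with exponential rate at most $2\sigma$. Hence $q_xy$ is the unique point of $\cW^i(x)$ equivalent to $y$.

The relation $\approx$ does not depend on $x$. It is preserved by $f$, which commutes with $b_+$. It is preserved by each $u\in G^i$, since $b_+^nub_+^{-n}\to1$. The class of $z$ contains $\cW^J(z)$. On a ball of subexponential size about $b_+^nz$, the image of this class is a disc of dimension $\dim E^J$, and so agrees with the local leaf of $\cW^J$. Every point of the class eventually enters these balls. This proves (a) and the first part of (d).

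If $y\approx y'$, then $b_+^ng(y,y')b_+^{-n}$ tends to $1$ with rate at least $\frac12$, so $g(y,y')\in G^J$. Now $G^I=G^i\ltimes G^J$ and
\[
g(w,q_xw)=g(x,q_xw)\,g(z,x)\,g(z,w)^{-1}.
\]
Reducing modulo $G^J$ proves the rest of (d).

For (c) we iterate $b_-$. It contracts $\cW^i(z)$ faster than the charts can degenerate. So $b_-^mw$ stays within $(4\ell_0(b_-^mx))^{-1}$ of $b_-^mz$ for all $m\ge0$. The coordinates of $b_-^mz$ in the chart at $b_-^mx$ have size at most $C^m\ell_0(x)d(x,z)$, as long as this number is at most $\frac14$. During this time $b_-^mw$ stays in the unit ball, and its $E^J$-coordinate is multiplied by at least $e$ at each step. Its initial $E^J$-coordinate is therefore at most $C(\ell_0(x)d(x,z))^\theta$ for some uniform $\theta>0$. Now (c) follows from \eqref{qest}.
\end{proof}

\subsection{From entropy to measures}

\begin{prop}\label{product}
For $x,z$ in a conull set with $z\in\cW^I(x)$, the measure $(q_x)_*m^i_z$ is proportional to $m^i_x$.
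\end{prop}

\begin{proof}
Let $\xi$ be adapted to $\cW^I$. Refining it by the fibers of the maps $q_x$ gives a partition $\xi'$ adapted to $\cW^J$. Choose $\zeta$ adapted to $\cW^i$ and refining $\xi$. Put $h=h(\cW^i)$ and $h'=h(\cW^J)$, so that $h(\cW^I)=h+h'$ by \eqref{entropy}. The probability measure
\[
\nu_x=(q_x)_*\mu^\xi_x
\]
on $\cW^i(x)$ depends only on $\zeta(x)$. We will show that at most small scales it looks like $m^i_x$.

\smallskip
\noindent\emph{Step 1.} We claim that for every $\varepsilon>0$,
\begin{equation}\label{lower}
\mu\{x:\nu_x(\zeta_n(x))\ge e^{-n(h+3\varepsilon)}\}\to1.
\end{equation}
Let $Y_n=\{y:\mu^{\xi'}_y(\xi_n(y))\le e^{-n(h'-\varepsilon)}\}$. By \eqref{smb}, $\mu(Y_n)\to1$. Hence, with probability tending to $1$,
\[
\mu^\xi_x(\xi_n(x)\cap Y_n)\ge\tfrac12\mu^\xi_x(\xi_n(x))\ge e^{-n(h+h'+\varepsilon)}.
\]
Each atom of $\xi'$ gives mass at most $e^{-n(h'-\varepsilon)}$ to $\xi_n(x)\cap Y_n$. Disintegrating over $q_x$, we obtain
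\[
\nu_x(q_x\xi_n(x))\ge e^{-n(h+2\varepsilon)}.
\]
For large $K$, the inclusion $q_x\xi_K(x)\subset\zeta(x)$ holds with probability as close to $1$ as we wish. By equivariance, $q_x\xi_{n+K}(x)\subset\zeta_n(x)$ holds with the same probability. This proves \eqref{lower}. In particular, $\nu_x(\zeta_n(x))>0$ for all $n\geq0$ and almost every $x$.

\smallskip
\noindent\emph{Step 2.} Put $Z_n(x)=\nu_x(\zeta_n(x))/\mu^\zeta_x(\zeta_n(x))$. By \eqref{smb} and \eqref{lower}, $\log Z_n\ge-o(n)$ in probability. Fix $K$, and consider the Hellinger affinity
\[
A_n(x)=\sum_D\sqrt{\nu_x(D\mid\zeta_n(x))\;\mu^\zeta_x(D\mid\zeta_n(x))}\ \in(0,1].
\]
The sum runs over the atoms $D\subset\zeta_n(x)$ of $\zeta_{n+K}$ that have positive $\mu^\zeta_x$-measure. The function $A_n$ is $\zeta_n$-measurable, and $\mathbb E(\sqrt{Z_{n+K}}\mid\zeta_n)=A_n\sqrt{Z_n}$. Thus, for $0\le n_0<K$,
\[
\int\frac{\sqrt{Z_{n_0+LK}}}{\prod_{j<L}A_{n_0+jK}}\,d\mu=\int\sqrt{Z_{n_0}}\,d\mu\le1.
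\]
Markov's inequality gives $\sum_{j<L}\log A_{n_0+jK}\ge-o(L)$ in probability. Since $1-A_n\le-\log A_n$ and $1-A_n$ is bounded, we conclude that
\begin{equation}\label{cesaro}
\frac1L\sum_{n<L}\int(1-A_n)\,d\mu\to0.
\end{equation}
The total variation distance between the two conditional distributions defining $A_n$ is at most $C\sqrt{1-A_n}$.

\smallskip
\noindent\emph{Step 3.} Put $\nu_x^{(n)}=(q_x)_*\mu_x^{\xi_{-n}}=f^{-n}_*\nu_{f^nx}$. Condition both $\nu^{(n)}_x$ and $m^i_x$ on $\zeta_{-K}(x)$, and let $e^K_n(x)$ be the total variation distance between the resulting distributions on $\zeta_K$. Apply \eqref{cesaro} with $2K$ in place of $K$, and use the invariance of $\mu$. This shows that $\int e_n^K\,d\mu\to0$ as $n\to\infty$ outside a set of density zero. By a diagonal argument, there is a sequence $n_j\to\infty$ with $e^K_{n_j}\to0$ almost everywhere for every $K$.

The atoms of $\zeta_K$ shrink to points, and the atoms $\zeta_{-K}(x)$ exhaust the leaf. So, for almost every $x$, suitable multiples of $\nu_x^{(n_j)}$ converge vaguely to $m^i_x$. Let $x,z$ be two such points in one leaf of $\cW^I$. For large $n$ they lie in the same atom of $\xi_{-n}$, and then $\nu_x^{(n)}=(q_x)_*\nu_z^{(n)}$ by Lemma \ref{hol}(a). Letting $n=n_j\to\infty$ proves the proposition.
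\end{proof}

From now on $I_0=\{1,\dots,r\}$, so $\cW^{I_0}$ is the stable foliation of $f$.

\begin{cor}\label{chains}
Let $X_0$ be a conull set. For almost every $x$ and $m_x^{I_0}$-almost every $z$, there are two chains of points of $X_0$ from $x$ to $z$. The steps of the first lie in leaves of $\cW^1,\dots,\cW^r$, in this order. The steps of the second lie in leaves of $\cW^r,\dots,\cW^1$, in this order.
\end{cor}
\begin{proof}
Take $I,i,J$ as above and a typical $x$. By Proposition \ref{product}, the preimage under $q_x$ of an $m^i_x$-null set is null in almost every $\cW^i$-leaf of $\cW^I(x)$. It is therefore $m^I_x$-null. So for $m^I_x$-typical $z$, the point $y=q_xz$ is $m^i_x$-typical, and in particular it lies in any prescribed conull set. The conditional measures of $m^I_x$ on the fibers of $q_x$ are the leafwise measures of $\cW^J$. So, given $y$, the point $z$ is $m^J_y$-typical. Starting with $I=I_0$, repeat this argument, always removing the left endpoint or always removing the right endpoint.
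\end{proof}

\subsection{Projection to $G/\Gamma$}

\begin{lemma}\label{support}
For almost every $x$, there is a neighborhood of $1$ in $G^{I_0}$ such that each of its non-empty open subsets $O$ satisfies $m^{I_0}_x\{z:g(x,z)\in O\}>0$.
\end{lemma}
\begin{proof}
Let $\eta$ be the lift of a partition of $G/\Gamma$ adapted to the $G^{I_0}$-orbits. Let $\xi$ be adapted to $\cW^{I_0}$ and refine $\eta$. The partitions $\eta_m$ increase to the partition into fibers of $\pi$, so
\[
H_\mu(\xi_n\mid\xi\vee\eta_n)=\sum_{m=1}^nH_\mu(\xi_1\mid\xi\vee\eta_m)=nh(\cW_F^{I_0})+o(n).
\]
Subtract this from $H_\mu(\xi_n\mid\xi)=nh(\cW^{I_0})$ and use \eqref{entropy}. We get
\[
\sum_{k=0}^{n-1}H_\mu(\eta_1\mid\eta\vee\xi_{-k})=H_\mu(\eta_n\mid\xi)=nh_G^{I_0}+o(n).
\]
The summands are non-decreasing in $k$, so they converge to $h_G^{I_0}=H_\mu(\eta_1\mid\eta)$. By the chain rule, $H_\mu(\eta_K\mid\eta\vee\xi_{-k})\to H_\mu(\eta_K\mid\eta)$ for every $K$. By Pinsker's inequality, the conditional distribution of $\eta_K$ given $\eta\vee\xi_{-k}$ converges in mean to its distribution given $\eta$, which comes from the Haar measure.

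Now $\mu_x^{\eta\vee\xi_{-k}}$ is a normalized restriction of $m^{I_0}_x$. Hence, for almost every $x$, the measure $m_x^{I_0}$ charges every atom of every $\eta_K$ that has positive Haar measure in $\eta(x)$. In the base, $\eta(x)$ contains an orbit neighborhood of $\pi x$, and every non-empty open subset of that neighborhood contains such an atom.
\end{proof}

\section{Symmetries of the leafwise measure on $\cW^p$}

\subsection{Graded displacement}
Let $Y_x=E^p(x)\cap E_F(x)=E_1(x)\oplus\dots\oplus E_k(x)$, where $E_j$ is the Oseledets space on which $f$ has exponent $-\lambda_j$, and $0<\lambda_1<\dots<\lambda_k$. If $Y_x=0$, we take $k=1$ and $E_1=0$.

Take the charts of (F2) for $\cW^p_F$ with $\varepsilon$ small. Cut off the nonlinear parts of the chart maps, and extend the charts by the dynamics. This identifies the whole leaf $\cW^p_F(x)$ with $Y_x$, and $f$ with
\[
\hf_x=\Lambda_x+R_x:Y_x\to Y_{fx}.
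\]
Here $\Lambda_x$ is linear and preserves the splitting, and $R_x$ vanishes to first order at $0$. After renaming $\varepsilon$, both $\Lip(R_x)$ and the $\kappa$-H\"older constant of $DR_x$ are at most $\varepsilon$. There is $\omega>0$, independent of small $\varepsilon$, such that $\hf_x$ and ${\rm Ad}(a)|_{\fu}$ contract by the factor $e^{-\omega}$. We write $\hf^n$ and $\Lambda^n$ for the compositions along an orbit, and $B_R$ for the ball of radius $R$ about $0$.

For a homeomorphism $\phi$ of $Y_x$, put
\[
\phi_n=\hf^n\phi\hf^{-n},\qquad \Delta_R(\phi)=|\phi(0)|+\Lip\big((\phi-\id)|_{B_R}\big).
\]
We say that $\phi$ is \emph{$\theta$-controlled} if $\Delta_n(\phi_n)\le e^{-\theta n}$ for all $n\ge1/\theta$. It is \emph{controlled} if this holds for some $\theta>0$.

\begin{lemma}\label{control}
If $\Delta_{r_n}(\phi_n)$ decays exponentially for some radii $r_n=e^{-o(n)}\le1$, then $\phi$ is controlled. The controlled homeomorphisms are locally bi-Lipschitz and form a group, and $\phi$ is controlled if and only if $\phi_1$ is.
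\end{lemma}
\begin{proof}
The maps $\hf^{\pm m}$ have Lipschitz constants at most $C^m$, and so do the H\"older constants of their derivatives. Suppose that $R\le1$ and $\Delta_R(\psi)\le1$. For $y,z\in B_R$, corresponding points of the segments $[y,z]$ and $[\psi y,\psi z]$ are within $2\Delta_R(\psi)$ of each other. Integrating $D\hf^{-m}$ along these two segments gives
\[
\Delta_{Re^{\omega m}}(\hf^{-m}\psi\hf^m)\le C^m\Delta_R(\psi)^\kappa\qquad(m\geq 1).
\]
Apply this to $\psi=\phi_{n+m}$ with $R=r_{n+m}$ and $m=\lceil\sigma n\rceil$, where $\sigma>0$ is small and fixed. This proves the first claim. Products, inverses and shifts of controlled maps satisfy its hypothesis with $r_n=1$. Finally, $\hf^n$ takes any bounded set into $B_1$ for large $n$, so controlled maps are locally Lipschitz.
\end{proof}

The next lemma replaces the non-stationary normal form of \cite{KK} used in \cite{Zh}. It linearizes one exponent at a time, and so it needs only $C^{1+\kappa}$ regularity.

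\begin{lemma}\label{graded}
For almost every $x$, there are closed equivalence relations $\sim_1,\dots,\sim_{k+1}$ on $Y_x$, each refining the previous one. The relation $\sim_1$ has a single class and $\sim_{k+1}$ is equality. For $j\le k$ there is a continuous function $D_j(y,z)\in E_j(x)$, defined for $y\sim_jz$, with the following properties.
\begin{enumerate}
\item[(a)] $D_j(y,z)+D_j(z,w)=D_j(y,w)$, and $D_j(y,z)=0$ if and only if $y\sim_{j+1}z$.
\item[(b)] $\hf_x$ respects the relations, and $D_j(\hf_xy,\hf_xz)=\Lambda_xD_j(y,z)$.
\item[(c)] A controlled $\phi$ respects the relations, and $D_j(\phi y,\phi z)=D_j(y,z)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $y\ne z$ and $v_n=\hf^nz-\hf^ny$. Let $i_n$ be the least index $i$ with $|\pr_iv_n|=|v_n|$, where $\pr_i$ is the projection to $E_i$. Since $|v_{n+1}-\Lambda v_n|\le\varepsilon|v_n|$, the gaps between the $\lambda_j$ give $i_{n+1}\le i_n$. Let $i(y,z)$ be the eventual value of $i_n$, and set $i(y,y)=k+1$. There is $\varepsilon'$, tending to $0$ with $\varepsilon$, such that
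\begin{align*}
i(y,z)\ge j&\ \Longrightarrow\ |v_n|\le e^{-(\lambda_j-\varepsilon')n}|v_0|\quad\text{for all }n\geq0,\\
i(y,z)=j&\ \Longrightarrow\ |v_n|=|\pr_jv_n|\ge c\,e^{-(\lambda_j+\varepsilon')n}\quad\text{for some $c>0$ and all large }n.
\end{align*}
We take $2\varepsilon'$ smaller than $\kappa\omega$ and than all the gaps. Define $y\sim_jz$ by $i(y,z)\ge j$. The two estimates show that this is a closed equivalence relation.

For $y,z$ in a bounded set, $|v_{n+1}-\Lambda v_n|\le Ce^{-\kappa\omega n}|v_n|$. Hence, for $y\sim_jz$, the limit
\[
D_j(y,z)=\lim_{n\to\infty}(\Lambda^n)^{-1}\pr_jv_n
\]
exists locally uniformly, and
\[
|\pr_jv_n-\Lambda^nD_j(y,z)|\le Ce^{-(\lambda_j-\varepsilon'+\kappa\omega)n}.
\]
Additivity and (b) follow from the definition. If $i(y,z)>j$, then $D_j(y,z)=0$. If $i(y,z)=j$, the lower bound above gives $D_j(y,z)\ne0$, and then $|v_n|=e^{-\lambda_jn+o(n)}$ by Oseledets' theorem. This proves (a).

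Replacing $y,z$ by $\phi y,\phi z$ changes $v_n$ by $O(e^{-\theta n}|v_n|)$. This does not change the rate of decay. It does not change $D_j$ either, because $|v_n|\le e^{-\lambda_jn+o(n)}$ and $(\Lambda^n)^{-1}$ has norm $e^{\lambda_jn+o(n)}$ on $E_j$. This proves (c).
\end{proof}

\subsection{The group of symmetries}
By (F1) we identify $\cW^p(x)$ with $U\times Y_x$, so that $x=(1,0)$. Let $\cH_x$ be the group of pairs $T=(c,\phi)$, with $c\in U$ and $\phi$ controlled, such that the map
\[
T(u,y)=(uc^{-1},\phi(y))
\]
multiplies $m^p_x$ by a constant. Put $\cH^j_x=\{T\in\cH_x:0\sim_j\phi(0)\}$. By Lemma \ref{graded}, this is a subgroup, and
\[
\rho_j:\cH^j_x\to U\times E_j(x),\qquad\rho_j(T)=(c,D_j(0,\phi(0)))
\]
is a homomorphism with $\rho_j^{-1}(U\times\{0\})=\cH^{j+1}_x$. Conjugation by $f$ maps $\cH^j_x$ onto $\cH^j_{fx}$. It acts on the image of $\rho_j$ by the automorphism $\Phi_x(c,v)=(aca^{-1},\Lambda_xv)$.

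The conditions defining $\cH^j_x$ are Borel in $(x,T)$. Sets obtained by projecting away $T$ are analytic, so all the objects below are $\mu$-measurable in $x$.

The group $\cH_x$ need not be finite-dimensional. Nevertheless we have the following, by an argument modeled on the proof of the open mapping theorem.

\begin{lemma}\label{closed}
For almost every $x$, the image $S_j(x)=\rho_j(\cH^j_x)$ is a closed connected subgroup of $U\times E_j(x)$.
\end{lemma}
\begin{proof}
Let $\bar S(x)$ be the closure of $S_j(x)$, so that $\Phi_x\bar S(x)=\bar S(fx)$. Let $\tau(x)\in(0,\infty]$ be the infimum of $|v|$ over those $v\in\fu\oplus E_j(x)$ for which $\exp v$ lies in $\bar S(x)$ but not in its identity component. Then $\tau(fx)\le e^{-\omega}\tau(x)$. By Poincar\'e recurrence, $\tau=\infty$ almost everywhere. Thus $\bar S(x)$ is connected.

Give $\bar S(x)$ the left-invariant Riemannian metric induced from $\fu\oplus E_j(x)$. The map $\Phi_x$ contracts this metric by $e^{-\omega}$, and its inverse is $C$-Lipschitz. By compactness, there are $\theta>0$ and a set $\Omega$ of positive measure with this property: for $y\in\Omega$, every point of the closed unit ball of $\bar S(y)$ is within $\frac12$ of $\rho_j(T)$ for some $\theta$-controlled $T\in\cH^j_y$. Call such elements $\rho_j(T)$ \emph{digits} at $y$. Moving along minimizing geodesics, we see that an element of $\bar S(y)$ at distance $R$ from $1$ is a product of at most $2R$ digits and one element of the unit ball.

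Fix a typical $x$, and let $n_1<n_2<\cdots$ be the times $n\ge1/\theta$ with $f^{-n}x\in\Omega$. Then $n_{l+1}-n_l=o(n_l)$. Let $O_l\subset\bar S(x)$ be the image under $\Phi^{n_l}$ of the unit ball of $\bar S(f^{-n_l}x)$. These sets shrink to the identity. Given $g\in O_1$, we can write inductively
\[
g\in g_2g_3\cdots g_l\,O_l,
\]
where $g_l$ is the image under $\Phi^{n_l}$ of a product of at most $L_l=2C^{n_l-n_{l-1}}=e^{o(n_l)}$ digits at $f^{-n_l}x$.

Lift each digit to a $\theta$-controlled symmetry, and conjugate it by $f^{n_l}$ into $\cH^j_x$. This gives an infinite word in $\cH^j_x$. Each letter $\phi$ coming from $g_l$ satisfies $\Delta_n(\phi_n)\le e^{-\theta(n_l+n)}$ for all $n\geq 1$. The sum of these bounds over all the letters is at most
\[
\sum_lL_le^{-\theta(n_l+n)}\le C_xe^{-\theta n}.
\]
For large $n$, it follows that the partial products, conjugated by $\hf^n$, map $B_1$ into $B_2$, converge uniformly on $B_1$, and satisfy $\Delta_1\le C'_xe^{-\theta n}$. Their inverses then converge uniformly on $B_{1/2}$.

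The sets $\hf^{-n}B_{1/2}$ exhaust $Y_x$. So the partial products and their inverses converge locally uniformly on $Y_x$. The limit is a homeomorphism, and it is controlled by Lemma \ref{control}. The $U$-components converge as well, since $g_2\cdots g_l\to g$. By this convergence, the limit map $T$ multiplies $m^p_x$ by a constant. Since $\sim_j$ is closed and $D_j$ is continuous, $T\in\cH^j_x$ and $\rho_j(T)=g$.

Thus the subgroup $S_j(x)$ contains the neighborhood $O_1$ of the identity in the connected group $\bar S(x)$, and the two groups are equal.
\end{proof}

For $1\le j\le k+1$, let $U_j(x)$ be the set of $U$-components of elements of $\cH^j_x$. For $j\le k$,
\begin{equation}\label{Uj}
U_j(x)=\pr_US_j(x),\qquad U_{j+1}(x)\times\{0\}=S_j(x)\cap(U\times\{0\}).
\end{equation}
The group $U\times E_j(x)$ is nilpotent and simply connected. So every $U_j(x)$ is a closed connected subgroup of $U$. We denote its Lie algebra by $\fu_j(x)$.

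\subsection{Loops of holonomies}

\begin{lemma}\label{loops}
For almost every $x$, we have $U_1(x)=U$.
\end{lemma}
\begin{proof}
Let $X_0$ be a conull set on which Lemma \ref{hol} and Proposition \ref{product} hold for all intervals, and on which all our tempered functions have subexponential growth along orbits. Take $x,z$ and the two chains from Corollary \ref{chains}. To a step from $y$ to $y'\in\cW^i(y)$ we attach a map $\cW^p(y)\to\cW^p(y')$ as follows.
\begin{itemize}
\item If $i=p$, the two leaves coincide and we take the identity.
\item If $i\ne p$, we take the holonomy $q_{y'}$ of Lemma \ref{hol} for the interval with endpoints $i$ and $p$, retracting onto $\cW^p(y')$.
\end{itemize}
Composing along the first chain and then backwards along the second gives a homeomorphism $T$ of $\cW^p(x)$. By Proposition \ref{product}, it multiplies $m^p_x$ by a constant.

The two chains realize the factorizations
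\[
g(x,z)=g_r\cdots g_1=g'_1\cdots g'_r,\qquad g_i,g'_i\in G^i.
\]
By Lemma \ref{hol}(d), a step with $i\ne p$ commutes with $U$ and preserves the coordinate $g(y,\cdot)\in U$. A step with $i=p$ multiplies this coordinate on the right by $g(y,y')^{-1}$. Therefore
\[
T(u,y)=(uc^{-1},\phi(y)),\qquad c=(g'_p)^{-1}g_p,
\]
for some homeomorphism $\phi$ of $Y_x$.

We check that $\phi$ is controlled. Under $f^n$, the two ends of each step approach each other exponentially along their leaf. Apply Lemma \ref{hol}(b) and (c) to each step. They show that, on a ball of radius $e^{-o(n)}$ in $\cW^p(f^nx)$, the map $f^nTf^{-n}$ has $C^{1+\theta}$ norm $e^{o(n)}$, takes values in the local leaf, and moves points by an exponentially small amount. The element $a^nca^{-n}$ is exponentially close to $1$, so the same statements hold for $\phi_n$. By interpolation, $\Delta_{r_n}(\phi_n)$ decays exponentially for some $r_n=e^{-o(n)}$. Lemma \ref{control} gives $T\in\cH_x$.

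The element $c$ is a polynomial function $c(g)$ of $g=g(x,z)$. The group $U_1(x)$ is closed, so by Lemma \ref{support} it contains $c(g)$ for every $g$ near $1$ in $G^{I_0}$. Take $g=\exp(Y)\exp(Z)$ with small $Y\in\fg^\gamma$ and $Z\in\fg^\delta$. This product is already in decreasing order, so $g_p=1$. The $\fg^\beta$-component of $\log g'_p$ is an $A$-equivariant polynomial in $(Y,Z)$. It is bilinear, because $\gamma$ and $\delta$ are linearly independent. By the Baker--Campbell--Hausdorff formula it equals $[Y,Z]$. By \eqref{brackets}, $\fu_1(x)$ therefore projects onto $\fu/[\fu,\fu]=\fg^\beta$. As $\fu$ is nilpotent, $\fu_1(x)=\fu$.
\end{proof}

\subsection{The proof of Theorem \ref{roots}}
Let $\vartheta\in\{\beta,2\beta\}$. The Lie algebras of the groups $S_j(x)$ form a measurable subbundle of $\fu\oplus E_j$ that is invariant under ${\rm Ad}(a)\oplus\Lambda$. Such a subbundle is the sum of its intersections with the Oseledets spaces. By the choice of $a$, the Oseledets space containing $\fg^\vartheta$ is $\fg^\vartheta\oplus E_j$ if $E_j=E^\vartheta_F$, and is $\fg^\vartheta$ otherwise. So \eqref{Uj} shows that the $\fu_j(x)$ are graded, and that
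\[
\dim(\fu_j\cap\fg^\vartheta)-\dim(\fu_{j+1}\cap\fg^\vartheta)\le
\begin{cases}\dim E_F^\vartheta&\text{if }E_j=E_F^\vartheta,\\ 0&\text{otherwise.}\end{cases}
\]
Summing over $j$ and using Lemma \ref{loops}, we obtain
\begin{equation}\label{count}
\dim E_F^\vartheta\ge\dim\fg^\vartheta-\dim(\fu_{k+1}(x)\cap\fg^\vartheta).
\end{equation}
Since ${\rm Ad}(a)$ is a scalar on $\fg^\vartheta$, the subspace $\fu_{k+1}(x)\cap\fg^\vartheta$ is an $f$-invariant function of $x$. By ergodicity it is constant. Every root is $\beta$ or $2\beta$ for some choice of $\beta$ in Section \ref{setup}. Hence Theorem \ref{roots} follows from \eqref{count} and the next lemma.

\begin{lemma}
The measure $\mu$ is invariant under every one-parameter subgroup $V$ tangent to $\fu_{k+1}\cap\fg^\vartheta$.
\end{lemma}
\begin{proof}
For almost every $x$ and every $c\in V$, there is $T\in\cH_x^{k+1}$ with $Tx=c^{-1}x$. This map is locally bi-Lipschitz, commutes with $V$, and multiplies the leafwise measure by a constant.

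Fix a typical leaf of $\cW^p$, with leafwise measure $m$. Choose $C^1$ coordinates $\R\times\R^d$ on it in which $V$ acts by translations of the first factor. For $m$-almost every point $(v_0,z_0)$, the maps above exist at that point, and the following two facts hold. Here $K$ is an interval with rational endpoints containing $v_0$ in its interior, and $\bar m(B)=m(K\times B)$.
\begin{itemize}
\item By the Besicovitch differentiation theorem, the measures $m(\,\cdot\times B(z_0,\epsilon))/\bar m(B(z_0,\epsilon))$ converge vaguely, as $\epsilon\to0$, to the leafwise measure $\nu$ of $\mu$ along the $V$-orbit $\R\times\{z_0\}$.
\item For each $L>1$, we have $\liminf_{\epsilon\to0}\bar m(B(z_0,L\epsilon))/\bar m(B(z_0,\epsilon))<\infty$. Indeed, otherwise $\bar m(B(z_0,\epsilon))=o(\epsilon^d)$, which happens only on a $\bar m$-null set.
\end{itemize}

Given $t\in\R$, take a map $T$ as above sending $(v_0,z_0)$ to $(v_0+t,z_0)$. It has the form
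\[
T(v,z)=(v+\tau(z),\psi(z)),
\]
where $\tau$ is continuous, $\tau(z_0)=t$, and $|\psi(z)-z_0|\le L|z-z_0|$ near $z_0$. If $D\subset\R$ is compact and $O\supset D+t$ is open, then for all small $\epsilon$,
\[
m(D\times B(z_0,\epsilon))\le C_T\,m(O\times B(z_0,L\epsilon)).
\]
Let $\epsilon\to0$ along a sequence given by the second fact. By regularity of $\nu$, we obtain $\nu(D)\le C'_T\,\nu(D+t)$ for every Borel set $D$. So $\nu$ is quasi-invariant under all translations, and is equivalent to the Lebesgue measure.

Let $\mu^V_x$ denote the leafwise measure along $V$, viewed as a measure on $V$ centered at $x$. For almost every $x$, the identity is a Lebesgue point of the density of $\mu^V_x$, and the density is positive there. The measures $\mu^V_{f^{-n}x}$ are the successive magnifications of $\mu^V_x$ at the identity. After normalization they therefore converge to the Haar measure, for almost every $x$. Since $f$ preserves $\mu$, the measure $\mu^V_x$ is itself Haar almost everywhere. This means that $\mu$ is $V$-invariant.
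\end{proof}

\end{document}
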